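\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=25truemm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\cO}{\mathcal O}
\newcommand{\vp}{\varphi}
\newcommand{\ho}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Tot}{Tot}

\begin{document}
\title{On relative de Rham-Witt cohomology of arbitrary degenerations\\ and vanishing cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the relative de Rham-Witt complex of a degenerating family which is neither smooth nor log smooth. Up to isogeny, its derived terms of large degree compute the crystalline vanishing cycles, in both mixed and equal characteristic. In equal characteristic, the ordinary complex of any model computes the log crystalline cohomology of a semistable hypercovering once $p$ and the Teichm\"uller lift of the parameter are inverted. Thus Hyodo-Kato cohomology is obtained from any proper model. With only $p$ inverted, the comparison holds on an affine model exactly when the model has no vanishing cycles.
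\end{abstract}

\tableofcontents

\section*{Introduction}

Illusie's de Rham-Witt complex \cite{Il} computes the crystalline cohomology of smooth schemes over a perfect field $k$ of characteristic $p$. Langer and Zink \cite{LZ} constructed a complex $W\Omega^\bullet_{X/Y}$ over a general base and extended this theorem to smooth morphisms. To treat degenerations, Hyodo and Kato \cite{HK} added log structures, and Matsuue \cite{Ma} defined a relative log complex $W\Lambda^\bullet_{X/Y}$. Hirayama and Shiho \cite{HS} showed that it computes relative log crystalline cohomology for log smooth saturated morphisms over a wide class of bases.

These theorems require a log smooth model. Varieties over local fields are not known to have such models, even after a finite extension. The complex of Langer and Zink, on the other hand, is defined for every model, and we ask what it computes. The answer is that, up to isogeny, singular fibres do no harm by themselves. The defect comes from the vanishing cycles, and these are stored in the terms of large degree.

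Write $LW\Omega^i$ for the derived functor of $W\Omega^i$, and $M_\Q=M[1/p]$. We prove the following.

\begin{enumerate}[(a)]
\item \emph{Arbitrary morphisms} (Theorem \ref{thm:slope}). For a complex $M$ with Frobenius $\vp$, put
\[M_{<r}=M[[u]]/(u\vp-p^r),\qquad M_{[r]}=\fib(M_{<r+1}\to M_{<r}).\]
These are the parts of slope $<r$ and of slope in $[r,r+1)$. For any morphism of pre-log $\mathbb F_p$-algebras, with derived log crystalline cohomology $C$, the complex $LW\Lambda^{<r}$ is $C_{<r}$ up to $p^{3r}$.

\item \emph{Mixed characteristic} (Theorem \ref{thm:mixed}). Let $\cO$ be a complete discrete valuation ring with residue field $k$ and fraction field $K$ of characteristic $0$. Let $X$ be of finite type over $\cO$, with $X_K$ smooth and fibres of dimension $\le d$. Let $\Phi$ be an integral form of the cone of the specialization map
\[R\Gamma(X_k,W\Omega^\bullet)\otimes K\to R\Gamma_{\rm dR}(\widehat X_K).\]
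Then, for every $i>d$,
\[R\Gamma(X,LW\Omega^i_{X/\cO})_\Q\cong\Big(\prod_m\Phi/p^m\Big)_\Q[i-1].\]
In particular the left hand side vanishes if and only if specialization is an isomorphism. For affine $X$, the ordinary module $W\Omega^{d+1}_{X/\cO}$ is isogenous to $\prod_mH^d(\Phi)/p^m$.

\item \emph{Equal characteristic} (Section \ref{sec:III}). Let $k$ be algebraically closed, and let $R$ be the integral closure of $k[[t]]$ in an algebraic closure of $k((t))$. Let $X$ be any $R$-scheme of finite presentation and $X_\bullet\to X$ a semistable hypercovering. Then
\[R\Gamma(X,W\Omega^\bullet_{X/R})\to R\Gamma(X_\bullet,W\Lambda^\bullet_{X_\bullet/R})\tag{$*$}\]
is an isomorphism after inverting $p[t]$. Let $\Phi$ be the cone of the corresponding map on special fibres, whose target is the Hyodo-Kato complex, and let $A=A_{\rm crys}(R/t)$. There are long exact sequences
\[\cdots\to H^j(X,LW\Omega^r)_\Q\to H^j(X_\bullet,W\Lambda^r)_\Q\to H^{j+r}\big((\Phi\ho A)_{[r]}\big)_\Q\to\cdots.\]
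For affine $X$, three conditions are equivalent: $(*)_\Q$ is an isomorphism; $\Phi_\Q=0$; and $(LW\Omega^r_{X/R})_\Q=0$ for all large $r$.
\end{enumerate}

For example, if $L/K$ is totally ramified of degree $e$, then (b) says that $W\Omega^1_{\cO_L/\cO}$ is isogenous to $\prod_m(\cO/p^m)^{e-1}$. So this module counts the vanishing cycles, whereas the length of $\Omega^1_{\cO_L/\cO}$ also includes the Swan conductor. One may view (b) and (c) as Witt vector analogues of Brieskorn's description of vanishing cohomology by relative differential forms \cite{Br}.

Our results hold up to isogeny. In (b) we recover only the de Rham realization of the vanishing cycles. In (c) we recover the Frobenius, but we do not treat the monodromy operator.

The closest published result for singular schemes is that of Berthelot, Bloch and Esnault \cite{BBE}, who identify Witt vector cohomology over a field with the slope $<1$ part of rigid cohomology. Lazda and P\'al \cite{LP}, and Le Bras and Vezzani \cite{LV}, construct $p$-adic cohomology over valued fields of characteristic $p$ by rigid analytic and motivic methods. The vanishing cycles studied by Geisser and Hesselholt \cite{GH} and by Morrow \cite{Mo} are different objects, namely \'etale sheaves attached to smooth models.

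Statement (a) is a form of the slope argument of Bloch and Illusie. It shows that Hodge-Witt cohomology, up to isogeny, ignores every complex on which Frobenius is nilpotent. The main work is to show that, modulo such complexes, derived crystalline cohomology has descent for proper maps (Section \ref{sec:desc}), and that log structures can be excised along the special fibre (Proposition \ref{prop:exc}). We borrow several ideas. The use of Frobenius against nilpotents and the contraction argument of Lemma \ref{lem:dwork} go back to Dwork, \cite{BO} and \cite{HK}. The use of derived blow-ups comes from Kerz, Strunk and Tamme \cite{KST}. The reduction of proper coverings to blow-ups and finite maps is due to Suslin and Voevodsky.

Section 1 proves (a) and the descent statements. Section 2 treats schemes over a field, as preparation. Sections 3 and 4 prove (b) and (c).

Throughout, $k$ is perfect and $W=W(k)$. Schemes are separated and of finite presentation over their base. Complexes are objects of derived $\infty$-categories, and tensor products, quotients, limits and completions of complexes are derived. The symbol $\ho$ denotes the $p$-completed tensor product. A module is \emph{bounded} if a power of $p$ kills it. We often use that a derived $p$-complete module $H$ with $H_\Q=0$ is bounded \cite{Bh2}, and that $1-p\theta$ is invertible for every endomorphism $\theta$ of a $p$-complete complex.

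\section{Preliminaries}

\subsection{Complexes with Frobenius}

\begin{definition}
Let $B$ be a $p$-complete ring with an endomorphism $\vp$; by default $B=\Z_p$. A \emph{$\vp$-complex} over $B$ is a $p$-complete complex $M$ with a linear map $\vp:M\to\vp_*M$.
\begin{enumerate}[(1)]
\item $M$ is \emph{null} if $p^c\vp^e=0$ on $H^*(M)$ for some $c,e$. A map is a \emph{$\vp$-isogeny} if its cone is null, and an \emph{isogeny} if the total cohomology of its cone is bounded.
\item $M$ has \emph{finite height} if $\vp^*M\to M$ has an inverse up to some $p^c$. If $\vp$ is bijective on $B$, this means that $\vp\psi=\psi\vp=p^c$ for some $\psi$.
\item For $r\ge0$, let $M_{<r}$ be the cone of $u\vp-p^r$ on $M[[u]]=\prod_n(\vp^n_*M)u^n$. The substitution $u\mapsto pu$ gives a map $M_{<r+1}\to M_{<r}$, whose fibre we denote by $M_{[r]}$. We put $S_r(M)=\fib(\vp-p^r)$.
\end{enumerate}
\end{definition}

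Null complexes, and complexes of finite height, are stable under cones. We have the exact sequence
\begin{equation}\label{eq:ses}
0\to H^j(M)[[u]]/(u\vp-p^r)\to H^j(M_{<r})\to\ker\big(u\vp-p^r\mid H^{j+1}(M)[[u]]\big)\to0.
\end{equation}

\begin{lemma}\label{lem:sl}
\begin{enumerate}[(1)]
\item If $M$ is null, then $H^*(M_{<r})$ is bounded.
\item If $\vp=p^r\vp'$, then $p^r$ kills $M_{<r}$.
\item If $\vp\psi=\psi\vp=p^c$ with $c<r$, then $M\to M_{<r}$ is an isogeny.
\item The maps $S_r(M)\to S_r(M_{<r+1})\leftarrow S_r(M_{[r]})$ are isogenies.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On the outer terms of \eqref{eq:ses} we have $p^{c+re}=u^ep^c\vp^e=0$.

(2) We have $u\vp-p^r=p^r(u\vp'-1)$, and $u\vp'-1$ is invertible.

(3) Let $H=H^j(M)$. Then $u\vp-p^r=\vp(u-p^{r-c}\psi)$ on $H[[u]]$, and $\vp$ is an isogeny. The map $H\oplus H[[u]]\to H[[u]]$, $(x,h)\mapsto x+(u-p^{r-c}\psi)h$, differs from an isomorphism by a multiple of $p$, so it is bijective.

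(4) The cone of $M\to M_{<r+1}$ is the cone of $\vp-p^{r+1}\lambda$ on $M[[u]]$, where $\lambda$ is the left shift. On the kernel and cokernel of this map in cohomology, $\vp-p^r=p^r(p\lambda-1)$ is an isogeny. On the outer terms of \eqref{eq:ses} we have $u(\vp-p^r)=p^r(1-u)$, so $\vp-p^r$ is an isogeny on $M_{<r}$.
\end{proof}

\begin{lemma}\label{lem:hom}
Let $M,L$ be $\vp$-complexes over $W$, with $\vp\psi=\psi\vp=p^c$ on $M$. Assume that $p^a\vp^m=p^{a+cm+1}\theta$ on $L$ for some $a,m\ge1$ and some $\theta:L\to\vp^m_*L$. Then the mapping complex $R{\rm Hom}_\vp(M,L)$ has bounded cohomology. The assumption holds with $\theta=0$ if $L$ is null.
\end{lemma}

\begin{proof}
The mapping complex is the fibre of $h\mapsto\vp h-h\vp$. It is isogenous to the fibre of $T-p^c$ on $R{\rm Hom}_W(M,L)$, where $T(h)=\vp h\psi$. Now $T-p^c$ divides $T^m-p^{cm}$, and $p^a(T^m-p^{cm})=p^{a+cm}(p\theta'-1)$ is an isogeny. The last assertion holds because, over $W$, a composite of two maps which vanish on cohomology is zero.
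\end{proof}

\subsection{Derived relative log de Rham-Witt complex}

Let $S$ be a pre-log algebra over a pre-log $\Z_{(p)}$-algebra $R$, and let $S_\bullet\to S$ be a simplicial resolution by free pre-log $R$-algebras. Using the complex of \cite{Ma}, extended by filtered colimits, we put
\[LW_m\Lambda^i=|W_m\Lambda^i_{S_\bullet/R}|,\qquad LW\Lambda^i=\lim_mLW_m\Lambda^i,\qquad C(S)=\lim_m|W_m\Lambda^\bullet_{S_\bullet/R}|.\]
Here $|\cdot|$ is the direct sum total complex. We define $LW\Lambda^{<r}$ in the same way from the stupid truncation. If $p$ is nilpotent in $R$, then $C(S)$ is the derived log crystalline cohomology over $W(R)$, by the comparison theorem for free algebras \cite[Thm.~2.5.2]{HS}.

Without log structures we write $\Omega$ for $\Lambda$. These functors extend to schemes by Zariski descent, and we abbreviate $R\Gamma(X,LW\Omega^i)$ to $LW\Omega^i(X)$. For smooth algebras $LW_m\Omega^i=W_m\Omega^i$. In general $H^0(LW_m\Omega^i_S)=W_m\Omega^i_S$, and hence
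\begin{equation}\label{eq:conn}
LW\Omega^i_S\in D^{\le0},\qquad H^0(LW\Omega^i_S)\to W\Omega^i_S\ \text{ is surjective}.
\end{equation}
In characteristic $p$, the absolute Frobenius makes all these objects into $\vp$-complexes.

\begin{theorem}\label{thm:slope}
For any morphism $R\to S$ of pre-log $\mathbb F_p$-algebras there are natural maps $C(S)_{<r}\to LW\Lambda^{<r}$, compatible in $r$, whose cones have cohomology killed by $p^{3r}$. In particular $C(S)_{[r]}$ is isogenous to $LW\Lambda^r[-r]$. The same holds for the underived complex $W\Lambda^\bullet_{S/R}$.
\end{theorem}

\begin{proof}
On $W_m\Lambda^i$, the map $\vp$ followed by restriction is $p^iF$, as one checks on generators. For $i<r$, let $\psi$ be the restriction followed by $p^{r-1-i}V$. Since $Vd=pdV$ and $FV=VF=p$, this is a nilpotent endomorphism of the complex $N=W_m\Lambda^{<r}$ with $\vp\psi=\psi\vp=p^r$. Thus $u\vp-p^r=(u-\psi)\vp$ on $N[[u]]$, and $u\mapsto\psi$ identifies the cone of $u-\psi$ with $N$.

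After realization and passage to the limit, we obtain a map $(LW\Lambda^{<r})_{<r}\to LW\Lambda^{<r}$. Its fibre is $\cone(\vp)[[u]]$, whose cohomology is killed by $p^{2r}$. On the fibre of $C(S)\to LW\Lambda^{<r}$, which is made of the terms of degree $i\ge r$, the map $\vp$ is $p^r$ times the map of complexes $p^{i-r}F$. We conclude by Lemma \ref{lem:sl}(2). The underived case uses the constant simplicial algebra $S$.
\end{proof}

\subsection{Descent}\label{sec:desc}

In this subsection $R$ is either $k$ or the ring $\overline{k[[t]]}$ of (c). Every finite diagram of $R$-schemes is a flat base change from $k$, or from a subring $k[[t']]\subset R$ finite over $k[[t]]$. We carry out geometric constructions over these noetherian rings. We write $X_\eta$ for the generic fibre, so $X_\eta=X$ if $R=k$.

For $R\ne k$, we call $X$ \emph{semistable} if it is Zariski locally \'etale over
\begin{equation}\label{eq:model}
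\Spec R[x_1,\dots,x_a,y_1^{\pm1},\dots,y_b^{\pm1}]/(x_1\cdots x_a-\tau),
\end{equation}
where $a\ge1$ and $\tau$ is a nonzero non-unit. We call $X$ \emph{good} if it is smooth (for $R=k$) or semistable (for $R\ne k$). By de Jong \cite[Thms.~4.1, 6.5]{dJ}, an integral $k$-scheme has a smooth alteration, and an integral flat $k[[t']]$-scheme has an alteration which is strictly semistable over a finite extension.

Since $R$ is perfect, $C$ is the $p$-completed derived crystalline cohomology. We use the following standard facts \cite[\S3]{Bh}, \cite[\S8.2]{BMS}.
\begin{itemize}
\item $C$ takes derived tensor products of rings to completed tensor products.
\item If $\tilde S$ lifts $S$ to $W(R)$, then $C(S)$ is the completed derived de Rham complex ${\rm dR}_{\tilde S/W(R)}$. If $\tilde S$ is an algebra over a smooth $W(R)$-algebra $P$, this complex has a finite filtration with graded pieces ${\rm dR}_{\tilde S/P}\otimes_P\Omega^j_P[-j]$.
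\item For a quotient by a regular sequence, with both rings $p$-torsion free, ${\rm dR}$ is the completed pd-envelope.
\end{itemize}

Let $\mathcal S$ be the category of derived $R$-schemes with bounded structure sheaf whose classical truncation is of finite presentation. For a presheaf $F$ and a closed subscheme $Z\subset X$, put $F(X,Z)=\fib(F(X)\to F(Z))$. We also write $Z$ for its inverse images. For a monic polynomial $h$ of degree $d$ on $X$, let $X^h\to X$ be the scheme of ordered roots of $h$, and let $\nu=\sum_{g\in\mathfrak S_d}g$.

\begin{definition}
A Zariski sheaf $F$ of $\vp$-complexes on $\mathcal S$ is \emph{admissible} if the following hold.
\begin{enumerate}[(D1)]
\item $F$ takes bijective closed immersions to $\vp$-isogenies.
\item If a proper morphism of schemes $X'\to X$ is an isomorphism outside $Z$, then $F(X,Z)\to F(X',Z)$ is a $\vp$-isogeny.
\item For affine $X$ and any $h$, some $p^c\nu$ kills the cohomology of $\cone(F(X)\to F(X^h))$.
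\end{enumerate}
We call $F$ \emph{strongly admissible} if it is admissible when $\vp$ is replaced by the identity.
\end{definition}

Both properties are stable under cones, because $\nu^2=d!\,\nu$. If $F$ is admissible, then $F_{<r}$ is strongly admissible, by Lemma \ref{lem:sl}(1) and \eqref{eq:ses}.

\begin{prop}\label{prop:adm}
The functor $C$ is admissible, and hence each $LW\Omega^i$ is strongly admissible. Moreover, in (D1) a power of $\vp$ is zero on the fibre as a morphism in $D(W(R))$.
\end{prop}

\begin{proof}
\textbf{Step 1: (D1).} By Postnikov towers, it suffices to treat a square-zero extension $i:S\to S'$ of animated $R$-algebras. The Frobenius ${\rm Fr}$ induces zero on cotangent complexes. Hence ${\rm Fr}_{S'}$ lifts to a map $g_0:S'\to S$, and the two lifts $g_0i$ and ${\rm Fr}_S$ of $i\,{\rm Fr}_S$ agree after precomposition with ${\rm Fr}_S$. So $g=g_0{\rm Fr}_{S'}$ satisfies $gi={\rm Fr}^2$ and $ig={\rm Fr}^2$. It follows that $\vp^4=0$ on the fibre of $C(S)\to C(S')$.

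\medskip\noindent
\textbf{Step 2: (D2) for closed immersions.} We may assume that $X=V(h_1,\dots,h_s)\subset\mathbb A^n_R$. Suppose first that $Z=V(f)$ and $X'=V(g)$, with $fg$ nilpotent on $X$. Lift $f,g,h_j$ to $P=W(R)[T_1,\dots,T_n]$, and let $\tilde S$ be the Koszul $P$-algebra of the $h_j$. For $q=p^m$, consider the square of quotients of $\Z_p[x,y]$ by
\[(x^qy^q),\qquad(x^q),\qquad(y^q),\qquad(x^q,y^q).\]
Take its derived base change to $\tilde S$ along $(x,y)\mapsto(f,g)$, and let $K_m$ be the total fibre of $C$ on the reduction modulo $p$. By Step 1 it suffices to show that $K_0$ is null. The map $\vp^m$ on $K_0$ factors through the transition map $K_m\to K_0$.

The four pd-envelopes have bases $x^ay^b/N$, where $N$ is respectively
\[\lfloor\min(a,b)/q\rfloor!,\qquad\lfloor a/q\rfloor!,\qquad\lfloor b/q\rfloor!,\qquad\lfloor a/q\rfloor!\,\lfloor b/q\rfloor!.\]
The first envelope is the intersection of the next two. So the total fibre of this square is $Q_m[-2]$, where $Q_m$ is the fourth envelope modulo the sum of the middle two. Since $(\lfloor a/pq\rfloor!)^2$ divides $\lfloor a/q\rfloor!$, the map $Q_{m+1}\to Q_m$ is zero. Now $K_m$ has a filtration, compatible in $m$, with the $n+1$ graded pieces
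\[\big({\rm dR}_{\tilde S/P}\otimes_P\Omega^j_P\big)\ho_{\Z_p[x,y]}Q_m[-j-2].\]
Hence $K_{n+1}\to K_0$ is zero on cohomology, and $K_0$ is null.

In general let $Z=V(f_1,\dots,f_a)$ and $X'=V(g_1,\dots,g_b)$, and put $Z_j=V(f_1,\dots,f_j)$. Applying the first case to $f_j$ and to $g_1,\dots,g_b$ in turn, we see that $C(Z_{j-1},Z_j)\to C(Z_{j-1}\cap X',Z_j\cap X')$ is a $\vp$-isogeny. These maps are the graded pieces of $C(X,Z)\to C(X',Z)$.

\medskip\noindent
\textbf{Step 3: (D2) in general.} First let $X'={\rm Bl}_IX$ with $V(I)\subset Z$. Working locally, write $I=(f_1,\dots,f_n)$. Hodge cohomology, and hence $C$, takes the blow-up square of the origin in $\mathbb A^n$ to a cartesian square \cite[IV.1]{Gr}. The same is true for its derived base change along $(f_j):X\to\mathbb A^n$. As a set, this derived blow-up is the union of ${\rm Bl}_IX$ and $\mathbb P^{n-1}_{V(I)}$. So Steps 1 and 2 show that $C(X,V(I))\to C(X',V(I))$ is a $\vp$-isogeny. Applying this also to ${\rm Bl}_IZ\to Z$, and using Step 2 again, we obtain (D2) for $X'$.

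For any $X'$, there is a blow-up $X''={\rm Bl}_IX$ with $V(I)\subset Z$ which factors through $X'$ \cite[5.7.12]{RG}. The induced map $X''\to{\rm Bl}_IX'$ is a closed immersion and is an isomorphism outside $Z$. So both $C(X,Z)$ and $C(X',Z)$ map to $C(X'',Z)$ by $\vp$-isogenies.

\medskip\noindent
\textbf{Step 4: (D3).} The map $X^h\to X$ is a base change of the finite flat map $V'=\mathbb A^d_{\Z_p}\to V=\mathbb A^d_{\Z_p}$ given by the elementary symmetric functions. So the cone in question is $C(X)\ho_{\Omega_V^\bullet}(\Omega^\bullet_{V'}/\Omega^\bullet_V)$. By Solomon's theorem \cite{So}, $(\Omega^\bullet_{V'})_\Q^{\mathfrak S_d}=(\Omega^\bullet_V)_\Q$. As $\Omega^\bullet_{V'}$ is finite over $\cO_V$, some $p^c\nu$ maps it into $\Omega^\bullet_V$.

The assertion on $LW\Omega^i$ follows from Theorem \ref{thm:slope}.
\end{proof}

By a \emph{hypercovering} of $X$ we mean a simplicial scheme $X_\bullet$, termwise proper over $X$, whose generic fibre is a proper hypercovering of $X_\eta$. By de Jong's theorems, hypercoverings with good terms exist.

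\begin{prop}\label{prop:dev}
Let $F$ be admissible and null on schemes with empty generic fibre. Let $a\in\Z\cup\{\infty\}$.
\begin{enumerate}[(1)]
\item If $\tau^{<a}F(X)$ is null for all good $X$ with $\dim X_\eta\le d$, then it is null for all $X\in\mathcal S$ with $\dim X_\eta\le d$.
\item If this holds for all $d$, then $F(X)_{<r,\Q}\cong\Tot F(X_\bullet)_{<r,\Q}$ for every hypercovering.
\end{enumerate}
\end{prop}

\begin{proof}
We begin with a construction. Let $X$ be integral and affine over one of our noetherian rings, and let $Y\to X$ be proper and surjective. Take a closed point of the fibre of $Y$ over the generic point of $X$, with residue field $L$. Adjoining suitably scaled generators of $L$ one at a time gives a tower of integral schemes $U_m\to\dots\to U_0=X$. Here $\cO(U_{j+1})=\cO(U_j)[z]/(h_j)$ with $h_j$ monic, and $U_m$ has function field $L$. The closure $U'$ of the graph of $U_m\dashrightarrow Y$ is proper and birational over $U_m$. Note that $U_j^{h_j}\to U_j$ factors through $U_{j+1}$.

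(1) We use induction on $\dim X_\eta$. By (D1), (D2) and Zariski descent, and after enlarging the noetherian base, we may assume that $X$ is integral, affine and flat, and has a good alteration $Y$. Then $U'\to Y$ is also birational. Choose a proper closed subset $Z\subset X$ outside which $U_m\leftarrow U'\to Y$ are isomorphisms. By (D2), $F(U_m,Z)$ is $\vp$-isogenous to $F(Y,Z)$, whose truncation $\tau^{<a}$ is null by induction.

The element $\nu$ acts on $F(U_j,Z)$ as a nonzero integer. So (D3) shows that $H^*F(X,Z)\to H^*F(U_m,Z)$ has bounded kernel. Hence $\tau^{<a}F(X,Z)$ is null, and so is $\tau^{<a}F(X)$.

(2) Put $F'=F_{<r,\Q}$. It has universal descent for Zariski coverings, and for the empty covering of a scheme with empty generic fibre. It also has universal descent for the coverings $\{X',Z\}$ of (D2) and $\{X^h\}$ of (D3). Indeed, by (D2), or by the formula $F'(T)=F'(T^h)^{h\mathfrak S_d}$, its restriction to $X$-schemes is a limit of presheaves $T\mapsto F'(T\times_XV)$ with $V\to X$ factoring through the covering.

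By the construction above and noetherian induction, every proper map which is surjective on generic fibres is a covering for the topology which these generate. Finally $F'$ takes values in $D^{\ge a-1}$, so it satisfies hyperdescent \cite[6.5.2.9]{Lu}.
\end{proof}

\section{De Rham-Witt complex of singular schemes (I)}

In this section the base is the field $k$. We prove two statements which will be applied to special fibres. For $i=0$ the first one is contained in \cite{BBE}.

\subsection{Comparison isomorphism (I)}

\begin{prop}\label{prop:field}
Let $X$ be a $k$-scheme of dimension $\le d$.
\begin{enumerate}[(1)]
\item $LW\Omega^i(X)\to R\Gamma(X,W\Omega^i)$ is an isogeny, and both sides have bounded cohomology for $i>d$.
\item $C(X)\to R\Gamma(X,W\Omega^\bullet)$ is a $\vp$-isogeny, and its target has finite height.
\item If $X$ is proper, then $H^n(X,W\Omega^\bullet)_\Q\cong H^n_{\rm rig}(X)$.
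\end{enumerate}
\end{prop}

\begin{proof}
Proposition \ref{prop:dev}(1) gives four facts, each of which is clear for smooth schemes. The complex $\tau^{<0}C(X)$ is null. The cone of $C(X)\to LW\Omega^{<r}(X)$ is null for $r>d$. The complex $\tau^{<0}LW\Omega^i(X)$ has bounded cohomology. The same holds for $LW\Omega^i(X)$ if $i>d$.

For a smooth hypercovering $X_\bullet$, Proposition \ref{prop:dev}(2) and Theorem \ref{thm:slope} give
\[LW\Omega^i(X)_\Q\cong R\Gamma(X_\bullet,W\Omega^i)_\Q.\]
If $X$ is affine, this map factors on $H^0$ through the surjection \eqref{eq:conn}. So that surjection has torsion kernel, which is therefore bounded. This proves (1).

Since $W\Omega^\bullet_X=W\Omega_X^{<r}$ for large $r$, (2) follows; the height is finite by the proof of Theorem \ref{thm:slope}. Finally, rigid cohomology has descent for proper hypercoverings \cite{Ts} and equals rational crystalline cohomology for smooth proper schemes \cite{Be}. This gives (3).
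\end{proof}

\subsection{Finite levels}

Let $C^{<i}_m$ be the derived functor of $P\mapsto\tau^{<i}(W\Omega^\bullet_P/p^m)$ on polynomial $k$-algebras.

\begin{prop}\label{prop:fin}
Let $X\in\mathcal S$ have classical truncation $X^{\rm cl}$ of dimension $<i$. One power of $p$ kills, for all $m$, the cohomology of $LW_m\Omega^i(X)$ and of the cone of $C^{<i}_m(X)\to R\Gamma(X^{\rm cl},W\Omega^\bullet)/p^m$.
\end{prop}

\begin{proof}
For polynomial algebras, $F^m$ induces an isomorphism $W_m\Omega^j\cong H^j(W\Omega^\bullet/p^m)$, and the sequence
\[0\to W\Omega^{j-1}\xrightarrow{(F^m,-F^md)}W\Omega^{j-1}\oplus W\Omega^j\xrightarrow{dV^m+V^m}W\Omega^j\to W_m\Omega^j\to0\]
is exact \cite[II.1.2, III.1.4]{IR}, \cite[\S2]{BLM}. So the functors
\[\prod_mLW_m\Omega^i\qquad\text{and}\qquad\prod_m\cone\big(C^{<i}_m\to LW\Omega^{<i}/p^m\big)\]
are finite extensions of shifts of countable powers of the $LW\Omega^j$. Hence they are strongly admissible. They vanish on smooth schemes of dimension $<i$. Now apply Propositions \ref{prop:dev}(1) and \ref{prop:field}(1).
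\end{proof}

\section{De Rham-Witt complex of singular schemes (II)}

Let $\cO$ be a complete discrete valuation ring of characteristic $0$, with residue field $k$, fraction field $K$ and ramification index $e$. We first decompose the kernel of reduction to $k$ by phantom components. Then we identify the $m$-th piece with the vanishing cycles modulo $p^m$.

\subsection{Decomposition of the relative de Rham-Witt complex}

\begin{lemma}\label{lem:ghost}
For polynomial $\cO$-algebras $P$ there are functorial complexes, compatible with restriction in $M$,
\[0\to\bigoplus_{0\le m<M}\big(p^m\Omega^i_{P/\cO}+d\Omega^{i-1}_{P/\cO}\big)\to W_M\Omega^i_{P/\cO}\to W_M\Omega^i_{P_k/k}\to0,\]
whose cohomology is killed by $p^n$ whenever $p^n\ge e$.
\end{lemma}

\begin{proof}
We use the basic Witt differentials of \cite[Props.~2.1, 2.16, 2.17]{LZ}; see also \cite[\S\S1.1, 2.3]{HS}. The group $W_M\Omega^\bullet_{P/\cO}$ is a direct sum of copies of $W_{M-u}(\cO)$. They are indexed by weights $w$ with denominator $p^u$, $u<M$, and partitions $\mathcal P=(I_0,I_1,\dots)$. The same holds over $\cO/p$ and over $k$. The kernel of $W_M(\cO/p)\to W_M(k)$ is killed by $p^n=V^nF^n$. So it suffices to describe the subgroup with coefficients $\eta\in W_{M-u}(p\cO)$.

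For $m<u$ the $m$-th phantom component $\omega_m$ vanishes on the summand $(w,\mathcal P)$. For $m\ge u$ it sends $\eta$ to a multiple of the $p$-basic element $\bar e(\kappa,\mathcal P)$, where $\kappa=p^mw$. The coefficient is ${\bf w}_{m-u}(\eta)$ if $I_0=\emptyset$, and $p^u{\bf w}_{m-u}(\eta)$ otherwise. The Witt polynomials give a bijection $W_{M-u}(p\cO)\to\prod_{j<M-u}p^{j+1}\cO$, by triangularity. So $(\omega_m)_m$ is injective on our subgroup, and its image is the direct sum of the modules
\[p^{m+1}\cO\,\bar e(\kappa,\mathcal P)\quad(I_0\ne\emptyset),\qquad p^{\min(m,{\rm ord}_p\kappa)+1}\cO\,\bar e(\kappa,\mathcal P)\quad(I_0=\emptyset).\]
The $\bar e(\kappa,\mathcal P)$ form a basis of $\Omega^\bullet_{P/\cO}$. Those with $I_0=\emptyset$ are closed, and otherwise $d\bar e(\kappa,(I_0,\dots))=p^{{\rm ord}_p\kappa}\bar e(\kappa,(\emptyset,I_0,\dots))$. So the $m$-th part of the image is $p(p^m\Omega^i+d\Omega^{i-1})$.
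\end{proof}

\subsection{Comparison isomorphism (II)}

We first define the specialization map, following \cite{BO}. If $p^n\ge e$, the $n$-th power of Frobenius on $P/p$ factors through $P_k$. Crystalline functoriality gives a $\vp^n$-semilinear map $\rho_n:C(P_k)\to\widehat\Omega^\bullet_{P/\cO}$, with $\rho_{n+1}=\rho_n\vp$. In coordinates it is induced by $T\mapsto T^{p^n}$, so its linearization is the base change to $\cO$ of $\vp^n$. By the proof of Theorem \ref{thm:slope}, we obtain:
\begin{equation}\label{eq:rho}
\text{on $H^j(-/p^m)$, the linearization of $\rho_n$ is an isogeny, uniformly in $P$ and $m$.}
\end{equation}

Let $X$ be an $\cO$-scheme with $X_K$ smooth and fibres of dimension $\le d$. Put
\[M=C(X\otimes^L_\cO k),\qquad M'=R\Gamma(X_k,W\Omega^\bullet),\qquad D=R\Gamma(X,\Omega^\bullet_{X/\cO})^\wedge.\]
Then $D_\Q$ is the de Rham cohomology of the rigid generic fibre $\widehat X_K$. Deriving $\rho_n$ gives a map $\rho_n:M\to D$. The map ${\rm pr}:M\to M'$ is a $\vp$-isogeny by (D1) and Proposition \ref{prop:field}. By Lemma \ref{lem:hom} there is a map of $\vp$-complexes $j:M'\to M$ with ${\rm pr}\circ j=p^c$, and $p^{-c}j$ is unique after inverting $p$. So
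\[{\rm sp}=p^{-c}\rho_n\,j\,\vp^{-n}:\ M'\otimes_WK\to D_\Q\]
is independent of all choices. For smooth $X$ it is the Berthelot-Ogus isomorphism.

We define the complex of \emph{vanishing cycles} $\Phi$ to be the cone of $\rho_nj:M'\otimes_{W,\vp^n}\cO\to D$. It is well defined up to isogeny, and $\Phi_\Q=\cone({\rm sp})$.

\begin{theorem}\label{thm:mixed}
For every $i>d$ there is an isomorphism
\[R\Gamma(X,LW\Omega^i_{X/\cO})_\Q\cong\Big(\prod_m\Phi/p^m\Big)_\Q[i-1].\]
This complex vanishes if and only if ${\rm sp}$ is an isomorphism. If $X$ is affine, then
\[\Gamma(X,W\Omega^{d+1}_{X/\cO})_\Q\cong\Big(\prod_mH^d(\Phi)/p^m\Big)_\Q.\]
\end{theorem}

\begin{proof}
Derive the sequence of Lemma \ref{lem:ghost}. By Proposition \ref{prop:fin}, the map
\begin{equation}\label{eq:unif}
\bigoplus_{m<M}L(p^m\Omega^i+d\Omega^{i-1})(X)\to LW_M\Omega^i(X)
\end{equation}
is an isogeny, uniformly in $M$. Let $B_m$ be the image of $d$ in $\Omega^i/p^m$. Then $p^m\Omega^i+d\Omega^{i-1}$ is an extension of $B_m$ by $\Omega^i$. The cohomology sheaves of $L\Omega^i_{X/\cO}$ are coherent and vanish on $X_K$, so each is bounded. Hence $LW\Omega^i(X)_\Q\cong(\prod_mLB_m(X))_\Q$.

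On polynomial algebras, $B_m[1-i]$ is the cone of $\tau^{<i}(\Omega^\bullet/p^m)\to\Omega^{<i}/p^m$. By \eqref{eq:rho}, we may replace the derived source by $C^{<i}_m(X\otimes^Lk)\otimes\cO$, for any large $n$. We may replace the derived target by $D/p^m$, because the cones of $L\Omega^{<i}_X\to\Omega_X^{<i}\leftarrow\Omega_X^\bullet$ have bounded cohomology in each degree. So $LW\Omega^i(X)_\Q[1-i]$ is the rationalized product of the cones of
\begin{equation}\label{eq:cm}
C^{<i}_m(X\otimes^Lk)\otimes\cO\to(M\otimes\cO)/p^m\xrightarrow{\rho_n}D/p^m.
\end{equation}
The endomorphism $p^c-j\circ{\rm pr}$ of $M$ factors through the null complex $\fib({\rm pr})$. After enlarging $n$, we therefore have $p^{a+c}\rho_n=p^a\rho_nj\circ{\rm pr}$ for some $a$. By Proposition \ref{prop:fin}, the map $C^{<i}_m(X\otimes^Lk)\to M'/p^m$ is an isogeny, uniformly in $m$. So the cone of \eqref{eq:cm} is isogenous to $\Phi/p^m$, uniformly in $m$. This proves the first formula.

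If $\Phi_\Q=0$, then each $H=H^j(\Phi)$ is bounded, and the right hand side vanishes. Conversely, if $\prod_mH/p^m$ is torsion, then $p^bH=p^{b+1}H$ for some $b$, and so $p^bH=0$ by completeness.

Finally let $X$ be affine. By \eqref{eq:unif}, the group $\lim^1_MH^{-1}(LW_M\Omega^{d+1}(X))$ is bounded. So $H^0(LW\Omega^{d+1}(X))$ is isogenous to $\Gamma(X,W\Omega^{d+1})$. Also $H^{d+1}(\Phi)$ is bounded, so $H^d(\Phi/p^m)$ is uniformly isogenous to $H^d(\Phi)/p^m$.
\end{proof}

\section{De Rham-Witt complex of singular schemes (III)}

Now $k$ is algebraically closed and $R=\overline{k[[t]]}$. Let $A_q=C(R/t^q)$, which is the completed pd-envelope of $([t]^q)\subset W(R)$. Put
\[J_q=\fib(W(R)\to A_q),\qquad A=A_1,\qquad J=J_1.\]
For semistable schemes, we show that the log structure makes no difference after tensoring with $J$. Descent extends this to all models. What remains is a complex over $A$, which we identify with $\Phi\ho_WA$.

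\subsection{Preliminaries on semistable schemes}

A semistable $R$-scheme $X$ descends to some $k[[t']]$. There it is log smooth and saturated for the log structure of functions invertible on the generic fibre. Pulling back to $R$ defines $W\Lambda^\bullet_{X/R}$. By the universal property, a pushout of the base monoid does not change this complex. So it is independent of $t'$ and functorial in $X$. Put $\Psi(X)=R\Gamma(X,W\Lambda^\bullet_{X/R})$.

The main theorem of \cite{HS} does not cover the base $R$, but the following proposition is a consequence of its proof.

\begin{prop}\label{prop:ss}
The comparison morphism identifies $\Psi(X)$ with the log crystalline cohomology of $X$ over $W(R)$.
\end{prop}

\begin{proof}
The assertion is \'etale local, so let $X=\Spec S$ be \eqref{eq:model}. Put $Q=\N[1/p]$ and $P=(Q\oplus_\N\N^a)\oplus\Z^b$, where $\N\to\N^a$ is the diagonal. Then $S=R[P]\otimes_{R[Q]}R$, where $q\in Q$ maps to $\tau^q$.

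The comparison map for $R[P]/R[Q]$ is a quasi-isomorphism. This follows from \cite[Thm.~3.3.1]{HS} for the monoids $p^{-n}\N$ by passing to the colimit. By \cite[Prop.~3.2.4]{HS} and its proof, $W_m\Lambda^i_{R[P]/R[Q]}$ is the part with weights in $P[1/p]$ of the corresponding module for $P^{\rm gp}/Q^{\rm gp}$, which is a direct sum indexed by basic Witt differentials. Each fibre of $P[1/p]\to(P^{\rm gp}/Q^{\rm gp})[1/p]$ is a translate of $Q$. Hence $W_m\Lambda^i_{R[P]/R[Q]}$ is a direct sum of modules $W(R[Q])/p^j$. The terms of the lifted de Rham complex have the same form. So all terms are Tor-independent of $W(R)$ over $W(R[Q])$.

Let $I=\ker(R[Q]\to R)$. By \cite[Prop.~3.11]{Ma}, $W_m\Lambda^\bullet_{S/R}$ is the quotient of $W_m\Lambda^\bullet_{R[P]/R[Q]}$ by the differential ideal generated by $W_m(IR[P])$. For $\alpha\in I$ we have $V^j[\alpha\beta]=[\alpha^{1/p^j}]V^j[\beta]$. So this quotient is the base change to $W(R)$, and the comparison map remains a quasi-isomorphism.
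\end{proof}

Suppose that a finite diagram of semistable schemes is defined over $k[[t]]$. Let $\mathcal N(X)$ be the log crystalline cohomology over $W[[t]]$, with log structure $1\mapsto t$ and $\vp(t)=t^p$. It has finite height, because $X$ is of Cartier type \cite[2.24]{HK}. By crystalline base change \cite[6.10]{Ka}, its base change along $t\mapsto[t]$ is $\Psi(X)$. Its base change along $t\mapsto0$ is the Hyodo-Kato complex $R\Gamma(X_k,W\Lambda^\bullet)$.

Let $\mathfrak B$ be the completed pd-envelope of $(t)\subset W[[t]]$, and $\mathfrak B^+=\ker(\mathfrak B\to W)$. The next lemma is a form of \cite[4.13]{HK}.

\begin{lemma}\label{lem:dwork}
Let $N$ be a $\vp$-complex of finite height over $\mathfrak B$. Put $N_0=N\ho_{\mathfrak B}W$ and $N^+=N\ho_{\mathfrak B}\mathfrak B^+$.
\begin{enumerate}[(1)]
\item $R{\rm Hom}_\vp(M,N^+)$ has bounded cohomology for every $M$ of finite height over $W$.
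\item There is a map $s:N_0\to N$ of $\vp$-complexes over $W$ which lifts some $p^b$. A power of $p$ is zero on the cone of $N_0\ho_W\mathfrak B\to N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $(p^m)!$ divides $(p^mj)!/j!$ for $j\ge1$, the map $\vp^m$ is divisible by $(p^m)!$ on $\mathfrak B^+$, and hence on $N^+$. So Lemma \ref{lem:hom} gives (1) and the existence of $s$.

The cone $N'$ in (2) has finite height, and $p^b=0$ on $N'\ho_{\mathfrak B}W$. So $p^b:N'\to N'$ factors through $N'\ho\mathfrak B^+$. For large $m$, the map $\vp^{m*}\mathfrak B^+\to\mathfrak B$ is divisible by $p^{b+1}$. Thus $p^b(1-p\theta)=0$ on $\vp^{m*}N'$ for some $\theta$, and $p^b=0$ there. We conclude because $N'$ has finite height.
\end{proof}

\subsection{Excision of the log structure}

\begin{prop}\label{prop:exc}
For semistable $X$, the map $C(X)\ho J\to\Psi(X)\ho J$ is a $\vp$-isogeny.
\end{prop}

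\begin{proof}
Let $E=\cone(C(X)\to\Psi(X))$. We may assume that $X=\Spec S$ is \'etale over \eqref{eq:model}. Let $\tilde S$ be its $p$-complete \'etale lift over $W(R)[x,y^{\pm1}]/(x_1\cdots x_a-[\tau])$, with the Frobenius lift which raises the coordinates to the $p$-th power.

\medskip\noindent
\textbf{Step 1: a filtration on $E$.} Resolve $\tilde S$ by free $\delta$-algebras $\tilde P_\bullet$ over $W(R)$. The $\delta$-structures give compatible maps $\tilde P_n\to W(\tilde P_n/p)$ and $\tilde S\to W(S)$. By \cite[Thm.~3.5]{LZ} and Proposition \ref{prop:ss}, they identify $E$, with its Frobenius, with the completed cone of
\[|\Omega^\bullet_{\tilde P_\bullet/W(R)}|\to\Lambda^\bullet_{\tilde S/W(R)}.\]
Let $E^j$ be the Hodge filtration of this cone, and $\iota:E^{j+1}\to E^j$ its transition map. Dividing $\vp$ by $p^j$ gives maps $\vp_j:E^j\to\vp_*E$ with $\vp_0=\vp$ and $\vp_j\iota=p\vp_{j+1}$.

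The graded piece $E^j/E^{j+1}$ is, up to shift, the completed base change of the cone of $L\Omega^j\to\Lambda^j$ for $\Z[x,y^{\pm1}]$ over $\Z[s]$, where $s=x_1\cdots x_a$. This cone is a perfect complex which vanishes after inverting $s$. For $j\ge a+b$ it is, up to shift, the Koszul complex of $ds$, which does not depend on $j$. So there is one integer $q$ such that $\alpha=[t]^q$ is zero on all the $E^j/E^{j+1}$. Choose maps $\theta_j:E^j\to E^{j+1}$ with $\iota\theta_j=\alpha$.

\medskip\noindent
\textbf{Step 2: $\vp$ factors through $E\ho A_q$.} The maps
\[z_j=\vp_j\theta_{j-1}\cdots\theta_0:E\to\vp_*E\]
satisfy $z_0=\vp$ and $pz_{j+1}=z_j\alpha$. Put $B=W(R)[z]/(pz-\alpha)$. Since $E\otimes B$ is the cone of $pz-\alpha$ on $\bigoplus_jEz^j$, the $z_j$ extend $\vp$ to a map $E\ho B\to\vp_*E$. As $\alpha\in pB$, the completion of $B$ is an $A_q$-algebra. So $\vp$ factors through $E\ho A_q$, that is, it vanishes on $E\ho J_q$.

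\medskip\noindent
\textbf{Step 3.} Consider the triangle
\[E\ho J_q\ho J\to E\ho J\to E\ho A_q\ho J.\]
By Step 2, $\vp$ kills the image of the first map. The complex $A_q\ho J$ is the fibre of $C(R/t^q)\to C(R/t^q\otimes^L_RR/t)$. A power of $\vp$ is zero on it by Proposition \ref{prop:adm}, and hence on the third term. So $E\ho J$ is null.
\end{proof}

\subsection{Comparison isomorphism (III)}\label{sec:III}

Let $X$ be any $R$-scheme, and let $X_\bullet$ be a hypercovering with semistable terms. If there is a proper map $Y\to X$ with $Y$ semistable and $Y_\eta=X_\eta$, we may take $X_\bullet=Y$. Put
\[\Psi=\Tot\Psi(X_\bullet),\qquad E=\cone(C(X)\to\Psi),\qquad H^n_{\rm HK}=H^n(X_{\bullet,k},W\Lambda^\bullet)_\Q.\]
We define the complex of \emph{vanishing cycles} by
\[\Phi=\cone\big({\rm sp}:R\Gamma(X_k,W\Omega^\bullet)\to R\Gamma(X_{\bullet,k},W\Lambda^\bullet)\big).\]

The functors $\ho J$, $\ho A$ and $(-)_{<r}$ have finite cohomological amplitude, since $R$ is a valuation ring. So they commute with these totalizations, as does inverting $p$. In any given range of degrees, we may also replace $\Tot$ by a finite partial totalization.

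The functor $F(X)=C(X)\ho J=\fib(C(X)\to C(X\otimes^LR/t))$ is admissible, and it is null if $X_\eta$ is empty. For semistable $X$, the complex $\tau^{<0}F(X)$ is null by Proposition \ref{prop:exc}. So Propositions \ref{prop:dev} and \ref{prop:exc} give $(E\ho J)_{<r,\Q}=0$, that is,
\begin{equation}\label{eq:main}
E_{<r,\Q}\xrightarrow{\ \cong\ }(E\ho A)_{<r,\Q}\qquad(r\ge0).
\end{equation}

\begin{theorem}\label{thm:gen}
The maps $R\Gamma(X,W\Omega^i_{X/R})\to R\Gamma(X_\bullet,W\Lambda^i)$ and $R\Gamma(X,W\Omega^\bullet_{X/R})\to\Psi$ are isomorphisms after inverting $p[t]$. If $X$ is proper, then $H^n(X,W\Omega^\bullet_{X/R})[1/p[t]]$ is finite free over $W(R)[1/p[t]]$, and there is a Frobenius equivariant isomorphism
\[H^n(X,W\Omega^\bullet_{X/R})\otimes_{W(R)}A[1/p[t]]\cong H^n_{\rm HK}\otimes_WA[1/p[t]].\]
\end{theorem}

\begin{proof}
We first show that $M_{<r}[1/p[t]]=0$ for every $\vp$-complex $M$ over $A$. Let $H=H^j(M)$ and $\beta=[t]^{pr}\in p^rA$. Recall that $\beta$ acts on $Hu^n$ through $\beta^{p^n}\in p^{r(n+1)}A$. If $\sum h_nu^n$ lies in the kernel of $u\vp-p^r$, then $p^{r(n+1)}h_n=0$. So $\beta$ kills this kernel. Next write $\beta^{p-1}=p^r\gamma$. With coefficientwise multiplication by $\beta$, we have
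\[(u\vp-p^r)(\beta h)=p^r\beta(u\gamma\vp-1)h.\]
So the image of $u\vp-p^r$ contains $(p^r\beta H)[[u]]$, and $p^r\beta$ kills the cokernel. Now use \eqref{eq:ses}.

By \eqref{eq:main} and Theorem \ref{thm:slope}, it follows that $LW\Omega^i(X)\to R\Gamma(X_\bullet,W\Lambda^i)$ is an isomorphism after inverting $p[t]$. For affine $X$, the source lies in $D^{\le0}$ and the target in $D^{\ge0}$. On $H^0$ the map factors through the surjection \eqref{eq:conn}. This proves the assertion on $W\Omega^i$ for affine $X$, and hence for all $X$. The assertion on the total complexes follows.

Let $X$ be proper. A sufficiently large skeleton of $X_\bullet$ is defined over some $k[[t']]$. The corresponding partial totalization $\mathcal N$ is a perfect complex of finite height over $W[[t']]$. So $H=H^j(\mathcal N)_\Q$ is a finite module over the principal ideal domain $W[[t']]_\Q$, and $\vp^*H\cong H$. As $\vp^*$ multiplies the dimension of the torsion submodule by $p$, the module $H$ is free. Thus $H^n(\Psi)_\Q$ is finite free over $W(R)_\Q$, with bijective Frobenius.

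Lemma \ref{lem:dwork} identifies its base change to $C(R/t')_\Q$ with that of $H^n_{\rm HK}$. Pulling back by a power of Frobenius gives the same over $C(R/t'^{p^m})_\Q$. This ring maps to $A_\Q$ for large $m$.
\end{proof}

\begin{theorem}\label{thm:van}
For every $r\ge0$ there is a long exact sequence
\[\cdots\to H^j(X,LW\Omega^r_{X/R})_\Q\to H^j(X_\bullet,W\Lambda^r)_\Q\to H^{j+r}\big((\Phi\ho_WA)_{[r]}\big)_\Q\to\cdots.\]
In particular, for $r\ge n+2$,
\[H^{n+1-r}(X,LW\Omega^r_{X/R})_\Q\cong H^n\big((\Phi\ho_WA)_{[r]}\big)_\Q.\]
Moreover, the reduction map $H^n(E_{<r})_\Q\to H^n(\Phi_{<r})_\Q$ is surjective for all $n,r$.
\end{theorem}

\begin{proof}
By \eqref{eq:main} and Theorem \ref{thm:slope}, it suffices to compare $E\ho A$ with $\Phi\ho_WA$ in a given range of degrees. So we replace $\Tot$ by a finite partial totalization. Replacing $t$ by another nonzero non-unit changes $A$ only by a complex on which a power of $\vp$ is zero. We may therefore assume that the whole finite diagram is defined over $k[[t]]$. Put
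\[M=C(X_k),\qquad M'=R\Gamma(X_k,W\Omega^\bullet),\qquad N=\mathcal N\ho_{W[[t]]}\mathfrak B.\]
Then $N$ is the log crystalline cohomology of $X_{\bullet,k}$ over $\mathfrak B$. Pull-back gives a map $\alpha:M\to N$ which lifts ${\rm sp}\circ{\rm pr}:M\to M'\to N_0$. Since $X\otimes_RR/t=X_k\otimes_kR/t$, (D1) and crystalline base change give a $\vp$-isogeny
\[E\ho A\to E':=\cone\big(\alpha:M\ho_WA\to N\ho_{\mathfrak B}A\big).\]

By Proposition \ref{prop:field} and Lemma \ref{lem:hom}, there is a map $j:M'\to M$ with ${\rm pr}\circ j=p^c$. Let $s$ and $b$ be as in Lemma \ref{lem:dwork}. The map $p^b\alpha j-p^cs\circ{\rm sp}:M'\to N$ factors through $N^+$, so it is killed by some $p^a$. Hence $p^{a+b}j$ and $p^{a+c}s$ induce a map $\Phi\ho_WA\to E'$.

The functor $\ho_WA$ is exact on derived $p$-complete modules, since $A$ is a completed free module. So it preserves null complexes, and $j\ho A$ is a $\vp$-isogeny. Together with Lemma \ref{lem:dwork}(2), this shows that $\Phi\ho_WA\to E'$ is a $\vp$-isogeny. This gives the exact sequence.

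Finally, the composite $\Phi\to\Phi\ho_WA\to E'\to\Phi$ is induced by powers of $p$ on $M'$ and $N_0$, so it is an isogeny. This gives the last assertion.
\end{proof}

\begin{cor}\label{cor:iff}
For affine $X$, the following conditions are equivalent.
\begin{enumerate}[(1)]
\item $R\Gamma(X,W\Omega^\bullet_{X/R})_\Q\to R\Gamma(X_\bullet,W\Lambda^\bullet_{X_\bullet/R})_\Q$ is an isomorphism.
\item $\Phi_\Q=0$.
\item $R\Gamma(X,LW\Omega^r_{X/R})_\Q=0$ for all large $r$.
\end{enumerate}
In particular, (1) and (2) do not depend on $X_\bullet$.
\end{cor}

\begin{proof}
Assume (2). Each $H^j(\Phi)$ is bounded, so Theorem \ref{thm:van} gives $LW\Omega^r(X)_\Q\cong R\Gamma(X_\bullet,W\Lambda^r)_\Q$. As in the proof of Theorem \ref{thm:gen}, both sides equal $\Gamma(X,W\Omega^r)_\Q$. This gives (1). It also gives (3), since $W\Omega^r_{X/R}=0$ for large $r$.

Assume (1). The reduction map $E\to\Phi$ factors through the cone of $R\Gamma(X,W\Omega^\bullet)\to\Psi$, whose cohomology groups are bounded. So $\Phi_{<r,\Q}=0$ for all $r$, by the last assertion of Theorem \ref{thm:van}. Lemma \ref{lem:sl}(3), applied to partial totalizations, gives (2).

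Assume (3). Let $H=H^n(\Phi)$, and choose $\psi$ with $\vp\psi=\psi\vp=p^c$ on $H$. For large $r>c$, Theorem \ref{thm:van} shows that $(\Phi\ho A)_{[r],\Q}$ has no cohomology in degrees $\le n$. So $(H\ho_WA)^{\vp=p^r}$ is torsion by Lemma \ref{lem:sl}(4).

Put $\epsilon_m=[t]^{p^m}/(p^m)!$ for $m\ge0$, and $\epsilon_m=[t^{p^m}]$ for $m<0$. For $x\in H$ and a large integer $a$, consider
\[\xi=\sum_{m\ge0}\frac{p^a\,(p^m)!}{p^{rm}}\,\vp^m(x)\otimes\epsilon_m+\sum_{m>0}p^{a+(r-c)m}\,\psi^m(x)\otimes\epsilon_{-m}.\]
The coefficients lie in $\Z_p$ and tend to $0$. So $\xi\in H\ho_WA$ is defined, as the image of an element of the completed free module on the displayed tensors. A computation in that free module gives $\vp\xi=p^r\xi$.

The $\epsilon_m$ are linearly independent over $k$ in $A/p=\bigoplus_j(R/t^p)\gamma_{pj}([t])$, where $\gamma$ denotes the divided powers. So there is a $W$-linear map $A\to W$ sending $\epsilon_0$ to $1$ and the other $\epsilon_m$ to $0$. It sends $\xi$ to $p^ax$. Hence $x$ is torsion, which proves (2).
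\end{proof}

We end with a consequence whose statement does not involve derived Hodge-Witt complexes. Recall that $S_r(C(X))_\Q$ is the syntomic cohomology $R\Gamma_{\rm syn}(X,\Q_p(r))$ of \cite{BMS}.

\begin{cor}
If $X$ is proper over $R$ and $r\ge n+2$, then
\[H^{n+1}_{\rm syn}(X,\Q_p(r))\cong\big(H^n(\Phi)\otimes_WA_\Q\big)^{\vp=p^r}.\]
\end{cor}

\begin{proof}
The complex $\Psi_{[r],\Q}$ lies in $D^{\ge r}$. So Lemma \ref{lem:sl}(4) and the proof of Theorem \ref{thm:van} identify the left hand side with $H^n(S_r(\Phi\ho A))_\Q$. The groups $H^j(\Phi)_\Q$ are finite dimensional by Proposition \ref{prop:field}(3). It remains to show that $\vp-p^r$ is surjective on $H\otimes A$, where $H=H^{n-1}(\Phi)_\Q$.

The operator $\psi$ on the truncations of degree $\le n$ shows that the slopes of $H$ lie in $[0,n+1]$. So $p^r\vp^{-1}$ is topologically nilpotent on $H\otimes W(R)$. Let $I\subset A$ be the closed ideal generated by the $\gamma_j([t])$ with $j>r$. Then $\vp(I)\subset p^{r+1}I$, so $p^{-r}\vp$ is topologically nilpotent on $H\otimes I$. Since $A_\Q=W(R)_\Q+I_\Q$, the surjectivity follows.
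\end{proof}

\end{document}
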